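# Isolated singularities and symmetry for the supercritical Lane–Emden equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the isolated singularities of positive solutions of $-\Delta_pu=u^q$, $1<p<n$, when $q$ lies strictly between the Sobolev exponents of dimensions $n$ and $n-1$. Every singularity is removable or asymptotic to the radial power solution. No a priori bound is assumed, and the range of $q$ is sharp. The theorem is new even for the Laplacian, where Bidaut-Véron and Véron proved it in 1991 assuming $u\le C|x|^{-2/(q-1)}$. We also classify global solutions. In particular, every positive solution of $-\Delta u=u^q$ in $\mathbb R^3$ with $q>5$ is radial, with no condition at infinity. The analogous statement fails in every dimension $n\ge4$, even for some $q<\frac{n+1}{n-3}$.

## 1. Introduction

Let $n\ge2$, $1<p<n$ and $q>p-1$, and consider
$$-\Delta_pu=u^q. \tag{1.1}$$
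A *solution* in an open set $G$ means a positive weak solution in $C^1(G)$. On a connected set, every nontrivial nonnegative weak solution in $W^{1,p}_{\rm loc}\cap L^\infty_{\rm loc}$ is of this kind [9, 20, 21]. Put $q_S(m)=\frac{mp}{m-p}-1$ if $m>p$, and $q_S(m)=\infty$ otherwise. Set
$$\alpha=\frac p{q+1-p},\qquad a=n-p(\alpha+1)=n-\alpha(q+1),\qquad b=a+\alpha=n-\alpha q .$$
If $b>0$, then $K|x|^{-\alpha}$ is a solution in $\mathbb R^n\setminus\{0\}$, where $K=(\alpha^{p-1}b)^{1/(q+1-p)}$. We work in the range
$$q_S(n)<q<q_S(n-1),\qquad\text{equivalently}\qquad 0<a<1. \tag{1.2}$$
For $p=2$ this is $\frac{n+2}{n-2}<q<\frac{n+1}{n-3}$. For $p\ge n-1$ it is the whole supercritical range.

### Previous results

Isolated singularities are now understood for $q\le q_S(n)$. For $p=2$ this is due to Lions [13], Aviles [1], Gidas–Spruck [10] and Caffarelli–Gidas–Spruck [6]. For general $p$, radial solutions were treated by Guedda–Véron [11]. Without symmetry, the results are due to:

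- Bidaut-Véron [2], below the Serrin exponent $\frac{n(p-1)}{n-p}$;
- Xu–Yang [23] and Ma–Zang [14], at the Serrin exponent;
- Xu–Yang [24], between the Serrin and Sobolev exponents;
- Yang [25], at $q=q_S(n)$.

For $q>q_S(n)$ there is no universal pointwise estimate, and the known theorems *assume* that
$$u(x)\le C|x|^{-\alpha}. \tag{1.3}$$
Let $p=2$ and let (1.2) hold. Bidaut-Véron and Véron [3] classified the singularities that satisfy (1.3) near $0$. An upper bound is still assumed in the recent work [22]. Zou [26] proved that entire solutions satisfying (1.3) at infinity are radial. For $p\ne2$ we know of no corresponding theorems, even under (1.3).

### New results

**Theorem 1.** *Assume (1.2), and let $u$ be a solution in $B_1\setminus\{0\}$. Then either $u$ extends to a solution in $B_1$, or $r^\alpha u(r\,\cdot)\to K|\cdot|^{-\alpha}$ in $C^1_{\rm loc}(\mathbb R^n\setminus\{0\})$ as $r\to0$. In the second case,*
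$$\lim_{x\to0}|x|^\alpha u(x)=K .$$

Let $\Phi(|x|)$ denote the unique radial entire solution with $\Phi(0)=1$.

**Theorem 2.** *Assume (1.2), and let $u$ be a solution in $\mathbb R^n$ or in $\mathbb R^n\setminus\{0\}$. Suppose that one of the following holds:*

(i) *$b<1$, that is, $(n-1-p)q<(n-1)(p-1)$;*

(ii) *$\displaystyle\liminf_{R\to\infty}\frac1R\int_{B_R\setminus B_1}u^{q+1}=0$.*

*Then $u=K|x|^{-\alpha}$, or $u=\lambda^\alpha\Phi(\lambda|x-z|)$ for some $\lambda>0$ and $z\in\mathbb R^n$.*

The bound (1.3) makes the integral in (ii) $O(R^a)$, so (ii) contains Zou's theorem. Condition (i) places no restriction on $u$, and it always holds when $p\ge n-1$. In particular:

**Corollary.** *For every $q>5$, every positive $C^2$ solution of $-\Delta u=u^q$ in $\mathbb R^3$ is radial about some point.*

With the classical results, this completes the classification of isolated singularities and of positive entire solutions of $-\Delta u=u^q$ in three dimensions, for all $q>1$.

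**Theorem 3 (sharpness).**

(a) *Let $p<n-1$. There are exponents $q\ge q_S(n-1)$, arbitrarily close to $q_S(n-1)$, for which (1.1) has a solution $|x|^{-\alpha}\omega(x/|x|)$ in $\mathbb R^n\setminus\{0\}$ with $\omega$ nonconstant.*

(b) *Let $p=2$ and $n\ge4$. For every $q<\frac{n+1}{n-3}$ close enough to $\frac{n+1}{n-3}$, there is a bounded nonradial entire solution, periodic in $x_n$, with $\int_{B_R}u^{q+1}=O(R)$.*

So the upper limit in Theorem 1 cannot be raised, sublinear growth in Theorem 2(ii) cannot be relaxed to linear growth, and the Corollary is special to dimension three. We do not decide whether (1.3) holds at every isolated singularity when $q\ge q_S(n-1)$.

### Method

Given a hyperplane, let $\tilde x$ be the mirror image of $x$, and put
$$w(x)=\min_{[\tilde x,x]}u .$$
We show that $w$ is a monotone supersolution. Its stress tensor then gives a bound for a quantity $D$ that measures the asymmetry of $u$. The bound involves only the values of $u$ far from the singularity. Under blow-up at scale $r$, the quantity $D$ is multiplied by $r^{1-a}$. Hence, when $a<1$, blow-up limits at all centres and scales are radial. This yields compactness, and (1.3) follows as a consequence.

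The condition $D=0$ is a form of Brock's local symmetry [5]. His Steiner symmetrization method was applied to singular solutions in [24, 25]. A related positivity principle, for intervals in superlevel sets and the Newton kernel, appears in [16]. We also use the doubling argument of [17], the idea of isolated blow-up points due to Schoen and Li (see [12]), and a selection of good spheres in the spirit of [18].

We assume (1.2) throughout Sections 2–6.

## 2. Preliminaries

Write
$$W(\xi)=\tfrac1p|\xi|^p,\quad A(\xi)=|\xi|^{p-2}\xi,\quad F(t)=\tfrac{t^{q+1}}{q+1},\quad E(u)=|\nabla u|^p+u^{q+1}.$$
The rescaling $u_{x,r}(y)=r^\alpha u(x+ry)$ preserves (1.1). Put $\gamma=\frac{n-p}{p-1}$, so that $b=(p-1)(\gamma-\alpha)>0$. We use the following standard facts.

**(F1)** A locally bounded sequence of solutions is precompact in $C^1_{\rm loc}$. On a connected set, each limit is zero or a solution [9, 20, 21].

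**(F2)** A solution is real analytic where its gradient does not vanish [15].

**(F3)** Let $f\ge0$ be bounded and Borel. If $v_1,v_2\in W^{1,p}_{\rm loc}$ satisfy $-\Delta_pv\ge f(v)$, then so does $\min(v_1,v_2)$. To see this, test with $\theta\varphi$ and $(1-\theta)\varphi$, where $\theta=\min\{1,(v_2-v_1)_+/\varepsilon\}$, add, and let $\varepsilon\to0$.

**(F4)** Suppose $v_k\in W^{1,p}_{\rm loc}$ are uniformly bounded, $-\Delta_pv_k\ge0$, and $v_k\to v$ a.e. Then $v\in W^{1,p}_{\rm loc}$ and $A(\nabla v_k)\to A(\nabla v)$ in $L^1_{\rm loc}$. This follows from Caccioppoli's inequality and [4].

**(F5)** (Doubling [17].) Let $\rho$ be positive and continuous on $\overline B_{2k\rho(x_0)}(x_0)$. Then this ball contains a ball $B_{k\rho(x)}(x)$ with $\rho(x)\le\rho(x_0)$ on which $\rho\ge\rho(x)/2$. Otherwise one could halve $\rho$ indefinitely without leaving the original closed ball.

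Recall also that removing a countable set from a connected open subset of $\mathbb R^n$ leaves it connected.

The next three lemmas are of a standard type (compare [2, 11, 19, 24]). We include the proofs.

**Lemma 2.1.** *Let $Z$ be a relatively closed countable subset of an open set $\Omega$, and let $u$ be a solution in $\Omega\setminus Z$. Let $0<M<\infty$ and $f_M(t)=t^q\mathbf 1_{\{0\le t<M\}}$.*

(a) *The function $v=\min(u,M)$ belongs to $W^{1,p}_{\rm loc}(\Omega)$, and $-\Delta_pv\ge f_M(v)$ in $\Omega$.*

(b) *$\int u^{q+1-p}\varphi^p\le\int|\nabla\varphi|^p$ for all $0\le\varphi\in C^1_c(\Omega)$.*

(c) *If $\Omega=B_{7R}$ and $Z\subset\{0\}$, then, with $C=C(n,p,q)$,*
$$\int_{B_{5R}}u^q\le CR^b,\qquad \int_{B_{5R}\cap\{u\le M\}}E(u)\le CMR^b .$$

*Proof.* Fix $\varphi$ as in (b). The set $Z$ has zero $p$-capacity. So there are smooth functions $0\le\chi_k\le1$, vanishing near $Z\cap\operatorname{supp}\varphi$, with $\chi_k\to1$ a.e. and $\|\nabla\chi_k\|_p\to0$. Put $\psi=\varphi\chi_k$.

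Testing with $(M-u)_+\psi^p$ gives $\|\psi\nabla v\|_p\le pM\|\nabla\psi\|_p$, so $v\in W^{1,p}_{\rm loc}(\Omega)$. The inequality in (a) holds off $Z$ by (F3), and it extends to $\Omega$ on testing with $\varphi\chi_k$. Testing (1.1) with $u^{1-p}\psi^p$ and using Young's inequality gives (b).

For (c), fix $0<\sigma<p-1$ with $(1+\sigma)(p-1)\le q-\sigma$. For a solution in $B_2(x)$, test with $u^{-\sigma}$ times a high power of a cutoff. Young's inequality gives
$$\int_{B_1(x)}\big(u^{q-\sigma}+u^{-1-\sigma}|\nabla u|^p\big)\le C .$$
By Hölder's inequality and scaling, $\int_{B_r(x)}|\nabla u|^{p-1}\le Cr^{b+1}$ whenever $u$ is a solution in $B_{2r}(x)$.

Now let $\psi$ be a standard cutoff, equal to $1$ on $B_{5R}\setminus B_{2\varepsilon}$ and supported in $B_{6R}\setminus B_\varepsilon$. Testing with $(1-u/M)_+\psi$ gives
$$\int\psi u^q(1-u/M)_++\frac1M\int_{\{u\le M\}}\psi|\nabla u|^p\le C(R^b+\varepsilon^b).$$
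Let $\varepsilon\to0$. Since $M$ is arbitrary, both estimates follow. ∎

**Lemma 2.2.** *If $u$ is a solution in $B_1\setminus\{0\}$ and $|x|^\alpha u(x)\to0$ as $x\to0$, then $u$ extends to a solution in $B_1$.*

*Proof.* Let $\omega=\omega(r)=\sup_{0<|x|\le r}|x|^\alpha u(x)$. Then $-\Delta_pu_{0,r}\le\omega^q|y|^{b-n}$ in $B_1\setminus\{0\}$. For $\delta>0$, the function
$$\psi_\delta(y)=\omega+\int_{|y|}^1\Big[s^{1-n}\Big(\frac{\omega^qs^b}b+\delta\Big)\Big]^{1/(p-1)}ds$$
satisfies $-\Delta_p\psi_\delta=\omega^q|y|^{b-n}$. It blows up like $|y|^{-\gamma}$, which is faster than $|y|^{-\alpha}$. By comparison, $u_{0,r}\le\psi_\delta$. Letting $\delta\to0$ gives $u_{0,r}\le\omega+C\omega^{q/(p-1)}|y|^{-\alpha}$. Thus
$$\omega(r/2)\le2^{-\alpha}\omega(r)\big(1+C\omega(r)^{\frac q{p-1}-1}\big).$$
It follows that $\omega(2^{-k})$ decays geometrically. The product of the factors in parentheses therefore converges, and $\omega(r)\le Cr^\alpha$. So $u$ is bounded near $0$. By Lemma 2.1(a), $u\in W^{1,p}_{\rm loc}(B_1)$, and the equation extends across $0$ on testing with $\varphi\chi_k$. ∎

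Call $U:(0,\infty)\to(0,\infty)$ a *profile* if $U'<0$ and $U(|x|)$ is a solution in $\mathbb R^n\setminus\{0\}$.

**Lemma 2.3.** *Every profile satisfies $r^\alpha U(r)\le\Lambda:=(n\gamma^{p-1})^{1/(q+1-p)}$, and $r^\alpha U(r)\to K$ as $r\to\infty$. Either $U=Kr^{-\alpha}$, or $U(|x|)$ extends to an entire solution.*

*Proof.* A dot denotes $r\,d/dr$. The positive functions $X=-rU'/U$ and $Y=rU^q/|U'|^{p-1}$ satisfy
$$\dot X=X\Big(X-\gamma+\frac Y{p-1}\Big),\qquad \dot Y=Y(n-qX-Y).$$
Neither blows up at a finite value of $\log r$, forward or backward. Hence $X\le\gamma$ and $Y\le n$.

Put $v=r^\alpha U$ and $m=(Xv)^{p-1}$. Since $v^{q+1-p}=X^{p-1}Y$, we have $v\le\Lambda$, and $m$ is bounded. Moreover,
$$\dot v=\alpha v-m^{1/(p-1)},\qquad \dot m=v^q-bm .$$
The function $\mathcal L=\frac{p-1}pm^{p/(p-1)}-\alpha vm+F(v)-\frac{a\alpha^{p-1}}pv^p$ satisfies
$$\dot{\mathcal L}=-a\big(m^{1/(p-1)}-\alpha v\big)\big(m-(\alpha v)^{p-1}\big)\le0 .$$
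On any limit of translates of the orbit as $\log r\to\pm\infty$, the function $\mathcal L$ is constant. Such a limit is therefore an equilibrium, with $v=0$ or $v=K$. So $v$ tends to $0$ or $K$ at each end.

The equilibrium with $v=K$ is the unique minimum point of $\mathcal L$ in the closed quadrant, because $\min_m\mathcal L=F(v)-b\alpha^{p-1}v^p/p$. Hence, if $v\to K$ as $r\to0$, then $v\equiv K$.

If $v\to0$ as $r\to0$, Lemma 2.2 applies. In this case the orbit is nonconstant, so $\mathcal L$ becomes negative. This forces $v\to K$ as $r\to\infty$. ∎

Let $\mathcal R$ consist of the zero function and all functions $U(|x-z|)$, where $U$ is a profile and $z\in\mathbb R^n$. For $V\in\mathcal R$, put $\Sigma(V)=\{z\}$ if $V=K|x-z|^{-\alpha}$, and $\Sigma(V)=\emptyset$ otherwise.

## 3. The reflection defect

Let $u\in C^1(G)$. A *chord* of $u$ is a segment $[x,y]\subset G$ such that
$$u(x)=u(y)<u\ \text{ on the open segment},\qquad \nabla u(x)\cdot(y-x)>0>\nabla u(y)\cdot(y-x).$$
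The chord is *balanced* if $\nabla u(y)$ is the mirror image of $\nabla u(x)$ in $(y-x)^\perp$. The strict inequalities give the following stability property.

**(S)** Let $[x,y]$ be a chord of $u$. Let $v$ be $C^1$-close to $u$ near $[x,y]$, and let $x_1,y_1$ be close to $x,y$. Then the minimum of $v$ on $[x_1,y_1]$ is attained only at endpoints. If $v(x_1)=v(y_1)$, then $[x_1,y_1]$ is a chord of $v$.

Let $H$ be a hyperplane with unit normal $e$, and let $H^+$ be the open side into which $e$ points. Write $\tilde x$ for the mirror image of $x$ in $H$, and $\tilde u(x)=u(\tilde x)$. Define
$$\Gamma=\{y\in H^+:\ [\tilde y,y]\text{ is an unbalanced chord of }u\}.$$
On $\Gamma$, the vectors $\xi=\nabla u$ and $\zeta=\nabla\tilde u$ satisfy $\xi\ne\zeta$, $\xi\cdot e<0$ and $\zeta\cdot e<0$. By (S), $\Gamma$ is relatively open in $\{u=\tilde u\}$, so it is a $C^1$ hypersurface.

Put $\beta(\xi,\zeta)=W(\zeta)-W(\xi)-A(\xi)\cdot(\zeta-\xi)$. This is positive for $\xi\ne\zeta$, by strict convexity. Define
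$$\Theta=\frac{|\xi\cdot e|\,\beta(\xi,\zeta)+|\zeta\cdot e|\,\beta(\zeta,\xi)}{|\xi-\zeta|}>0\quad\text{on }\Gamma,$$
$$D_H(u;G)=\int_\Gamma\Theta\,d\mathcal H^{n-1},\qquad D(u;G)=\sup_HD_H(u;G).$$
By reflection, $D_H$ does not depend on the choice of side. The *defect* $D$ is monotone in $G$, and it vanishes exactly when all chords in $G$ are balanced. Since $\Theta$ is homogeneous of degree $p$,
$$D\big(u_{x,r};(G-x)/r\big)=r^{1-a}D(u;G). \tag{3.1}$$

The defect is also lower semicontinuous. Suppose that each compact subset of $G$ lies in $G_j$ for large $j$, that $u_j\to u$ in $C^1_{\rm loc}(G)$, and that $H_j\to H$. Then
$$D_H(u;G)\le\liminf_j D_{H_j}(u_j;G_j). \tag{3.2}$$
Indeed, near each point of $\Gamma$, the sets $\{u_j=\tilde u_j\}$ are graphs converging in $C^1$ to $\Gamma$. By (S) they lie in $\Gamma_j$, and the integrands converge uniformly. A partition of unity gives (3.2).

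The following estimate is the main step of the paper.

**Proposition 3.1.** *Let $Z\subset\{0\}$, and let $u$ be a solution in $B_{5R}\setminus Z$. Let $0<M\le\infty$. Let $I\subset(3R,4R)$ have positive measure, and suppose that $u(x)\le M$ whenever $|x|\in I$. Then*
$$D(u;B_R\setminus Z)\le\frac3{|I|}\int_{\{R<|x|<4R,\ u\le M\}}E(u)\,dx .$$
*In particular, $D(u;B_R\setminus Z)<\infty$.*

*Proof.* By (3.2), it suffices to bound $D_H$ for hyperplanes that meet $B_R$ and miss $0$. Rotate so that $H=\{x_n=\lambda\}$ with $0<\lambda<R$, and take $e=e_n$. Write $x=(x',\lambda+s)$ and $\Omega=B_{5R}\cap\{s>0\}$. For $x\in\Omega$ we have $|\tilde x|<|x|$, so we may define
$$w(x)=\inf_{[\tilde x,x]\setminus Z}u .$$
Then $0\le w\le u$, and $w$ is nonincreasing in $x_n$. It is locally Lipschitz off the $x_n$-axis.

*Step 1: $w\in W^{1,p}_{\rm loc}(\Omega)$ and $-\Delta_pw\ge w^q$.*

Fix $\sigma>0$, a ball $B\Subset\Omega\cap\{\sigma/2<s<\sigma\}$, and $N>\sup_Bu$. For $0\le h\le\sigma$, put
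$$v_h^\pm(x)=\min\{u(x',\lambda\pm(s-h)),\,N\},\qquad x\in B .$$
As $h$ varies, the numbers $\pm(s-h)$ fill exactly the interval $[-s,s]$. Each $v_h^\pm$ is the composition of $\min(u,N)$ with an isometry mapping $B$ into $B_{5R}$. By Lemma 2.1(a), it satisfies $-\Delta_pv\ge f_N(v)$ in $B$.

Let $h_1=0,h_2,\dots$ be dense in $[0,\sigma]$, and put $w_k=\min_{i\le k,\,\pm}v_{h_i}^\pm$. Then $w_k\le u<N$ in $B$, so $-\Delta_pw_k\ge w_k^q$ by (F3). Off the axis, $w_k$ decreases to $w$. By (F4), the claim holds in $B$. Such balls cover $\Omega$.

*Step 2: the stress inequality.*

For $0\le v\in W^{1,p}_{\rm loc}\cap L^\infty_{\rm loc}$, put
$$J[v]=\big(W(\nabla v)-F(v)\big)e-(\partial_nv)A(\nabla v).$$
Let $0\le\varphi\in C^1_c$ and $v^h=v(\cdot-he)$. By convexity of $W$, as $h\to0$,
$$\begin{aligned}
\big\langle-\Delta_pv-v^q,\ \varphi(v^h-v)\big\rangle
&\le\int\varphi\big(W(\nabla v^h)-W(\nabla v)\big)+\int(v^h-v)\big(A(\nabla v)\cdot\nabla\varphi-v^q\varphi\big)\\
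&=h\int J[v]\cdot\nabla\varphi+o(h).
\end{aligned}$$
If $v$ is a solution, the left side vanishes for both signs of $h$, so $\operatorname{div}J[v]=0$. If $v=w$ and $h>0$, then $w^h\ge w$, and the left side is nonnegative by Step 1. Hence
$$\mu:=-\operatorname{div}J[w]$$
is a nonnegative Radon measure on $\Omega$.

*Step 3: $\mu(\Gamma)=D_H(u;B_R\setminus Z)$.*

Near a point of $\Gamma$ we have $w=\min(u,\tilde u)$, by (S). The fields $J[u]$ and $J[\tilde u]$ are continuous and divergence free there. The outer unit normal of $\{u<\tilde u\}$ is $(\xi-\zeta)/|\xi-\zeta|$. On $\Gamma$,
$$\begin{aligned}
(J[u]-J[\tilde u])\cdot(\xi-\zeta)
&=(W(\xi)-W(\zeta))(\xi_n-\zeta_n)-\big(\xi_nA(\xi)-\zeta_nA(\zeta)\big)\cdot(\xi-\zeta)\\
&=-\xi_n\,\beta(\xi,\zeta)-\zeta_n\,\beta(\zeta,\xi).
\end{aligned}$$
By the divergence theorem, $\mu=\Theta\,\mathcal H^{n-1}|_\Gamma$ near that point.

*Step 4: the mass of $\mu$.*

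Let $x$ be a point off the axis at which $w$ is differentiable. Let $x^*\in[\tilde x,x]$ satisfy $w(x)=u(x^*)$.

- If $x^*=x$ or $x^*=\tilde x$, then $u$ or $\tilde u$, respectively, touches $w$ from above at $x$.
- Otherwise $\partial_nu(x^*)=0$, and $y\mapsto u(y',x^*_n)$ touches $w$ from above at $x$.

In all cases,
$$\nabla_{x'}w(x)=\nabla_{x'}u(x^*),\qquad |\partial_nw(x)|=|\partial_nu(x^*)|, \tag{3.3}$$
and $\partial_nw(x)=0$ unless $x^*\in\{x,\tilde x\}$.

The component $J[v]\cdot e$ is even in $\partial_nv$, so $J[w](x)\cdot e=J[u](x^*)\cdot e$. Since $u$ is $C^1$ near $H\cap\overline B_{4R}$, it follows that
$$(J[w]-J[u])\cdot e\to0\quad\text{as }s\to0,\ \text{essentially uniformly in }B_{4R}. \tag{3.4}$$

Define $\eta(x)=|I\cap(|x|,\infty)|/|I|$. This Lipschitz function equals $1$ on $B_{3R}$ and vanishes outside $B_{4R}$. It satisfies $|\nabla\eta|=\mathbf 1_I(|x|)/|I|$, and $\partial_n\eta\le0$ in $\Omega$.

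In $\Omega$ we have $\mu=-\operatorname{div}(J[w]-J[u])$. Test this with $\eta\,\chi(s/\varepsilon)$, where $\chi$ is smooth and nondecreasing, $\chi=0$ near $0$, and $\chi=1$ on $[1,\infty)$. By (3.4), the term containing $\chi'$ tends to zero with $\varepsilon$. Hence
$$\mu(\Gamma)\le\int_\Omega(J[w]-J[u])\cdot\nabla\eta .$$
We have $|J[u]|\le2E(u)$. Since $W(\nabla w)\,\partial_n\eta\le0$, (3.3) gives
$$\begin{aligned}
J[w]\cdot\nabla\eta&\le|\nabla\eta|\big(F(w)+|\partial_nw||\nabla w|^{p-1}\big)\\
&\le|\nabla\eta|\big(E(u)(x)+E(u)(\tilde x)\,\mathbf 1_{\{u(\tilde x)\le u(x)\}}\big).
\end{aligned}$$
If $x\in\Omega$ and $|x|\in I$, then $u(x)\le M$ and $R<|x|-2\lambda\le|\tilde x|<4R$. Reflecting the integral of the last term to the other side of $H$ gives the estimate. ∎

## 4. Solutions with zero defect

**Proposition 4.1.** *Let $Z\subset\mathbb R^n$ be closed and countable. If $u$ is a solution in $G=\mathbb R^n\setminus Z$ and $D(u;G)=0$, then $u$ agrees in $G$ with a member of $\mathcal R$.*

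*Proof. Step 1: there is a chord.* Fix $x\in G$. By Lemma 2.1(b),
$$|\{u\ge u(x)\}\cap B_R(x)|=O(R^{n-p})\quad\text{as }R\to\infty .$$
Almost every line through $x$ misses $Z$. So there is a segment $[x-h,x+h]\subset G$ with $u(x\pm h)<u(x)$. By Sard's theorem in one dimension, the restriction of $u$ to this segment has a regular value $t_0$ with $\max u(x\pm h)<t_0<u(x)$. The closure of the component of $\{u>t_0\}$ in the segment that contains $x$ is a chord $[x_0,y_0]$.

*Step 2: $u$ is radial near $y_0$.* By (S), if $x$ is near $x_0$, $y$ is near $y_0$ and $u(x)=u(y)$, then $[x,y]$ is a chord. By hypothesis it is balanced, so $|\nabla u(y)|=|\nabla u(x)|$. Taking $x$ on the line through $x_0$ and $y_0$, we see that $|\nabla u|=g(u)$ near $y_0$, for a smooth function $g>0$.

Put $\nu=\nabla u(x_0)$ and
$$\psi(y)=\frac{\nu\cdot(y-x_0)}{|y-x_0|^2}.$$
The vector $|y-x_0|^2\nabla\psi(y)$ is the mirror image of $\nu$ in $(y-x_0)^\perp$. It therefore equals $\nabla u(y)$ on the hypersurface $\{u=t_0\}$ near $y_0$. So $\psi$ is constant on this hypersurface. Since $\psi(y_0)>0$, the set $\{\psi>\psi(y_0)\}$ is a ball $B_{r_0}(z)$. The hypersurface is an open piece of its boundary, and $\nabla u$ points inward there.

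The smooth function $d=\int_u^{t_0}dt/g(t)$ satisfies $|\nabla d|=1$, so its gradient lines are straight. They cross the sphere orthogonally and outward. Hence $d=|y-z|-r_0$ near $y_0$. Thus $u=U(|y-z|)$ near $y_0$, with $U'<0$.

*Step 3: continuation.* Extend $U$, as a solution of the radial equation, to the maximal interval $(r_-,r_+)\subset(0,\infty)$ on which $U>0$ and $U'<0$.

In the connected set $\{r_-<|y-z|<r_+\}\setminus Z$, consider the points near which $u=U(|\cdot-z|)$. They form a nonempty open set. At a limit point of this set we have $|\nabla u|=|U'|\ne0$, so both functions are analytic nearby, by (F2). The set is therefore also closed. Hence $u=U(|\cdot-z|)$ in the whole annulus, off $Z$.

Suppose that $r_+<\infty$. Evaluating at a point of $\partial B_{r_+}(z)\setminus Z$ shows that $U$ and $U'$ have finite limits at $r_+$, with $U(r_+)>0$. Also $U'(r_+)<0$, because $r^{n-1}|U'|^{p-1}$ increases. This contradicts maximality.

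Suppose that $r_->0$. The same argument forces $U'(r_-)=0$. Apply Lemma 2.1(a) with $M>U(r_-)$. Use the radial test function that equals $1$ on $B_{r_-}(z)$ and falls linearly to $0$ at radius $r_-+\varepsilon$. We obtain
$$0<\int_{B_{r_-}(z)}f_M(u)\le C\sup_{(r_-,\,r_-+\varepsilon)}|U'|^{p-1}\to0\quad\text{as }\varepsilon\to0,$$
a contradiction. So $U$ is a profile. ∎

## 5. Compactness without a priori bounds

**Proposition 5.1.** *Let $G=\mathbb R^n$ or $G=\mathbb R^n\setminus\{0\}$. Let $u_j$ be solutions in open sets $G_j$, where each compact subset of $G$ lies in $G_j$ for large $j$. If $D(u_j;G_j)\to0$, then there is $V\in\mathcal R$ such that a subsequence converges to $V$ in $C^1_{\rm loc}(G\setminus\Sigma(V))$.*

We first show that an isolated blow-up point leaves a singularity in the limit.

**Lemma 5.2.** *Let $u_j$ be solutions in $B_{2\delta}$ with $D(u_j;B_{2\delta})\to0$. Suppose that $u_j\le C|x-z_j|^{-\alpha}$ with $z_j\to0$. Let $x_j$ be a maximum point of $u_j$ in $\overline B_\delta$, and suppose that $u_j(x_j)\to\infty$. Then $x_j\to0$, and along a subsequence:*

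(a) *$\liminf_j u_j(x)\ge\frac K2|x|^{-\alpha}$ for all small $x\ne0$;*

(b) *$\limsup_j|y_j-x_j|^\alpha u_j(y_j)\le\Lambda$ whenever $y_j\to0$.*

*Proof.* Put $\rho_j=u_j(x_j)^{-1/\alpha}$. Then $|x_j-z_j|\le C\rho_j$, so $x_j\to0$ and
$$u_j\le C(\rho_j+|x-x_j|)^{-\alpha}\quad\text{in }B_\delta .$$
Hence, if $\rho_j\le s_j\to0$, the functions $(u_j)_{x_j,s_j}$ are precompact in $C^1_{\rm loc}(\mathbb R^n\setminus\{0\})$. By (3.1), (3.2) and Proposition 4.1, all their limits lie in $\mathcal R$.

For $s_j=\rho_j$, a subsequence converges in $C^1_{\rm loc}(\mathbb R^n)$. The limit attains its maximum $1$ at the origin, so it equals $U(|y|)$ for a bounded profile $U$. Fix this subsequence.

By Lemma 2.3, there is $L\ge1$ with $r^\alpha U(r)>K/2$ for $r\ge L$. Let $r_j$ be the largest number in $[L\rho_j,\delta/2]$ such that
$$|x-x_j|^\alpha u_j(x)\ge K/2\quad\text{for }L\rho_j\le|x-x_j|\le r_j. \tag{5.1}$$
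Then $r_j/\rho_j\to\infty$.

Suppose that $s_j\le r_j$, $s_j\to0$ and $s_j/\rho_j\to\infty$ along some subsequence. Every limit of $(u_j)_{x_j,s_j}$ is then a member of $\mathcal R$ that is at least $\frac K2|y|^{-\alpha}$ in $B_1\setminus\{0\}$. By Lemma 2.3,
$$(u_j)_{x_j,s_j}\to K|y|^{-\alpha}\quad\text{in }C^1_{\rm loc}(\mathbb R^n\setminus\{0\}). \tag{5.2}$$
If $r_j\to0$ along a subsequence, then equality holds in (5.1) somewhere on $|x-x_j|=r_j$. This contradicts (5.2) with $s_j=r_j$. Thus $\liminf r_j>0$, and (5.1) gives (a).

For (b), put $s_j=|y_j-x_j|$. Along subsequences where $s_j/\rho_j$ is bounded, use the convergence to $U$ and the bound $r^\alpha U\le\Lambda$. Along subsequences where $s_j/\rho_j\to\infty$, use (5.2) and $K\le\Lambda$. ∎

*Proof of Proposition 5.1.* For a solution $u$, let $\ell_u(x)$ be the supremum of all $r$ such that $B_r(x)$ lies in the domain of $u$ and, for some $z\in\mathbb R^n$,
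$$|y-z|^\alpha u(y)\le2\Lambda\quad\text{for all }y\in B_r(x).$$
The function $\ell_u$ is positive and scales as a length. It is $1$-Lipschitz unless it is identically infinite.

*Step 1.* Assume that
$$\liminf_j\ \inf_S\ell_{u_j}>0\quad\text{for every compact }S\subset G. \tag{5.3}$$
We prove the proposition under this assumption. We also show that, if $G=\mathbb R^n$, then $\ell_{u_j}(0)\ge2$ for infinitely many $j$.

Choose a cover of $G$ by open balls $B^i$, locally finite in $G$, such that $u_j\le2\Lambda|y-z_j^i|^{-\alpha}$ on $B^i$ for large $j$. Along a subsequence, $z_j^i\to z^i\in\mathbb R^n\cup\{\infty\}$ for each $i$. The set $Z_0=\{z^i:z^i\in B^i\}$ is locally finite in $G$, and the sequence $u_j$ is locally bounded in $G\setminus Z_0$.

Fix a small closed ball about each point of $Z_0$. After a diagonal extraction, the maximum of $u_j$ on each such ball either stays bounded or tends to infinity. Let $Z\subset Z_0$ be the set of points of the second kind. After a further extraction, the conclusions of Lemma 5.2 hold at each point of $Z$, and $u_j\to V$ in $C^1_{\rm loc}(G\setminus Z)$.

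The complement of $G\setminus Z$ in $\mathbb R^n$ is closed and countable. By (F1), (3.2) and Proposition 4.1, $V\in\mathcal R$. By Lemma 5.2(a), $Z\subset\Sigma(V)$. This proves the asserted convergence.

Now let $G=\mathbb R^n$. There are two cases.

- If $Z=\emptyset$, the convergence is uniform on $B_2$, and $|y-z|^\alpha V\le\Lambda$ for some $z$.
- If $Z=\{z\}$, then $V=K|y-z|^{-\alpha}$. Let $x_j\to z$ be as in Lemma 5.2. Part (b) of that lemma and the convergence away from $z$ give $\limsup_j\sup_{B_2}|y-x_j|^\alpha u_j\le\Lambda$.

In both cases, $\ell_{u_j}(0)\ge2$ for large $j$ in the subsequence.

*Step 2: (5.3) always holds.* Otherwise $\ell_{u_j}(y_j)\to0$ along a subsequence, with $y_j$ in a compact subset of $G$. Choose $k_j\to\infty$ with $k_j\ell_{u_j}(y_j)\to0$. By (F5), there are points $x_j$ such that $r_j=\ell_{u_j}(x_j)\to0$ and the functions $v_j=(u_j)_{x_j,r_j}$ satisfy
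$$\ell_{v_j}(0)=1,\qquad \ell_{v_j}\ge\tfrac12\ \text{ on }B_{k_j}.$$
Their defects tend to zero by (3.1). Step 1, with $G=\mathbb R^n$, gives $\ell_{v_j}(0)\ge2$ for some $j$. This is a contradiction. ∎

## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 1

By Proposition 3.1, $D(u;B_{1/5}\setminus\{0\})<\infty$. By (3.1), the corresponding defects of $u_{0,r}$ tend to zero as $r\to0$. So, by Proposition 5.1, every sequence $r_j\to0$ has a subsequence along which
$$u_{0,r_j}\to V\in\mathcal R\quad\text{in }C^1_{\rm loc}\big(\mathbb R^n\setminus(\{0\}\cup\Sigma(V))\big).$$
Call such a $V$ a *tangent*. It remains to identify the tangents.

Put $h_v(r)=\int_{B_1}\min(v_{0,r},1)$, a continuous function of $r$. Along a subsequence as above, dominated convergence gives
$$h_u(\sigma_jr_j)\to h_V(\sigma)\quad\text{whenever }\sigma_j\to\sigma\in(0,\infty). \tag{6.1}$$
Let $h_*=\int_{B_1}\min(K|y|^{-\alpha},1)$. By Lemma 2.3, every $V\in\mathcal R$ has two properties:

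- if $V\ne0$, then $h_V>0$ and $h_V(\sigma)\to h_*$ as $\sigma\to\infty$;
- if $V\ne K|x|^{-\alpha}$, then $h_V(\sigma)\to0$ as $\sigma\to0$.

*Case 1: $\liminf_{r\to0}h_u(r)>0$.* By (6.1) and the second property, every tangent is $K|x|^{-\alpha}$. This is the second alternative of the theorem.

*Case 2: $h_u(r)\to0$.* Every tangent is zero, and the convergence is uniform on the unit sphere. So $|x|^\alpha u\to0$, and the singularity is removable by Lemma 2.2.

*Case 3: $\liminf h_u=0<\limsup h_u$.* Fix $0<c<\min(h_*,\limsup h_u)$. Choose $s_j\to0$ with $h_u(s_j)\to0$. Let $r_j$ be the largest $r<s_j$ with $h_u(r)=c$, so that $h_u\le c$ on $[r_j,s_j]$.

A tangent $V$ along $r_j$ has $h_V(1)=c$, so $V\ne0$ and $h_V>0$. By (6.1), this forces $s_j/r_j\to\infty$. Hence $h_V\le c<h_*$ on $[1,\infty)$, contradicting the first property. So Case 3 does not occur. ∎

### Proof of Theorem 2

Regard $u$ as a solution in $\mathbb R^n\setminus\{0\}$. It suffices to show that
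$$\liminf_{R\to\infty}D(u;B_R\setminus\{0\})=0. \tag{6.2}$$
Indeed, by monotonicity all chords are then balanced, so $u\in\mathcal R$ by Proposition 4.1. Lemma 2.3 and uniqueness for the radial initial value problem then give the stated forms.

**Under (ii).** Test (1.1) with $u$ times the $p$-th power of a cutoff, and use $R^{-p}u^p\le u^{q+1}+R^{a-n}$. This gives
$$\int_{B_{4R}\setminus B_R}E(u)\le C\int_{B_{5R}\setminus B_{R/2}}u^{q+1}+CR^a .$$
The right side is $o(R)$ along a sequence $R\to\infty$. Proposition 3.1, with $M=\infty$ and $I=(3R,4R)$, gives (6.2).

**Under (i).** We need two claims. Their constants depend only on $n,p,q$.

**Claim A.** *There are $\varepsilon_0,M_0>0$ with the following property. If $v$ is a solution in $B_1$ with $D(v;B_1)\le1$ and $v(0)>M_0$, then $\int_{B_1}v^q\ge\varepsilon_0$.*

Otherwise there are solutions $v_j$ with $D(v_j;B_1)\le1$, $v_j(0)\to\infty$ and $\int_{B_1}v_j^q\to0$. Choose $r_j\to0$ so slowly that $r_j^\alpha v_j(0)\to\infty$ and $r_j^{-b}\int_{B_1}v_j^q\to0$. Apply Proposition 5.1 to $(v_j)_{0,r_j}$, with $G=\mathbb R^n$. The limit is zero by Fatou's lemma, so the convergence is locally uniform in $\mathbb R^n$. This contradicts $r_j^\alpha v_j(0)\to\infty$.

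**Claim B.** *There are $R_0$ and $C_0$ with the following property. Let $R\ge R_0$ and $Z\subset\{0\}$. Let $v$ be a solution in $B_{7R}\setminus Z$ with $D(v;B_1(x))\le1$ for $3R<|x|<4R$. Then*
$$D(v;B_R\setminus Z)\le C_0R^{b-1}.$$

By Claim A and Lemma 2.1(c), a maximal $2$-separated subset of $\{3R<|x|<4R:\ v>M_0\}$ has at most $CR^b$ points. So the radii $r\in(3R,4R)$ with $\max_{\partial B_r}v>M_0$ have total measure at most $4CR^b$. Since $b<1$, this is at most $R/2$ for large $R$. Apply Proposition 3.1 with $M=M_0$ and with $I$ the set of remaining radii. Lemma 2.1(c) then gives the claim.

Now, for $x\ne0$, put
$$\rho(x)=\sup\{r\le|x|:\ r^{1-a}D(u;B_r(x))\le1\}.$$
This function is $1$-Lipschitz, and it is positive by Proposition 3.1. Fix $R_1\ge\max(R_0,8)$ with $C_0R_1^{b-1}\le8^{a-1}$. We show that
$$\rho(x)\ge|x|/(4R_1)\quad\text{for all }x\ne0. \tag{6.3}$$

If (6.3) fails, then (F5) with $k=2R_1$ gives a ball $B_{2R_1\rho(x)}(x)\subset\mathbb R^n\setminus\{0\}$ on which $\rho\ge\rho(x)/2$. Put $r=\rho(x)/4$ and $v=u_{x,r}$. Then $v$ is a solution in $B_{8R_1}$, and $D(v;B_1(y))\le1$ for $|y|<4R_1$, by (3.1). Claim B gives $D(v;B_8)\le8^{a-1}$, that is,
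$$(8r)^{1-a}D(u;B_{8r}(x))\le1 .$$
Thus $\rho(x)\ge8r=2\rho(x)$, which is impossible.

By (6.3), $D(u;B_1(x))\le1$ for $|x|>4R_1$. Claim B now gives $D(u;B_R\setminus\{0\})\le C_0R^{b-1}$ for all large $R$. This proves (6.2). ∎

## 7. Proof of Theorem 3

We use the Crandall–Rabinowitz theorem [7] in the following form. Let $\mathcal F(\phi,\kappa)$ be a smooth map between Banach spaces with $\mathcal F(0,\kappa)=0$, and put $L_\kappa=D_\phi\mathcal F(0,\kappa)$. Suppose that $L_{\kappa_0}$ is Fredholm of index zero, that its kernel is spanned by $\phi_*\neq0$, and that $\partial_\kappa L_{\kappa_0}\phi_*$ is not in its range. Then there is a continuous curve of zeros $(s\phi_*+o(s),\kappa_s)$ through $(0,\kappa_0)$.

### Part (a)

The function $K|x|^{-\alpha}\omega(x/|x|)$ solves (1.1) if and only if, on $\mathbb S^{n-1}$,
$$-\operatorname{div}(N^{p-2}\nabla\omega)+\alpha bN^{p-2}\omega=\alpha^{p-1}b\,\omega^q,\qquad N=(\alpha^2\omega^2+|\nabla\omega|^2)^{1/2}.$$
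Near $\omega=1$, the difference of the two sides is a smooth map $C^{2,1/2}\to C^{0,1/2}$ on axially symmetric functions, with parameter $q$. Its linearization at $\omega=1$ is $-\alpha^{p-2}(\Delta_{\mathbb S^{n-1}}+pb)$.

The number $pb=n-p+(p-1)a$ has positive derivative in $q$. When $a=1$ it equals $n-1$, which is a simple eigenvalue of $-\Delta_{\mathbb S^{n-1}}$ in the axially symmetric class. So nonconstant positive solutions bifurcate from $q=q_S(n-1)$. By Theorem 1, their exponents satisfy $q\ge q_S(n-1)$.

### Part (b)

We bifurcate periodic solutions from a lower-dimensional solution, following an idea of Dancer [8]. The exponent is treated as an unknown.

Let $d=n-1\ge3$ and $q_0=\frac{d+2}{d-2}$, and write $x=(y,t)\in\mathbb R^d\times\mathbb R$. Put
$$Q(y)=\Big(1+\frac{|y|^2}{d(d-2)}\Big)^{-\frac{d-2}2},\qquad P=q_0Q^{q_0-1},\qquad Q_1=\tfrac{d-2}2Q+y\cdot\nabla Q .$$
Then $-\Delta Q=Q^{q_0}$ and $-\Delta Q_1=PQ_1$. Since $Q$ minimizes the Sobolev quotient, $-\Delta-P$ has exactly one negative eigenvalue $-\kappa_0$. Its eigenspace is spanned by a positive, radial, exponentially decaying function $\psi$. We seek solutions of
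$$-\Delta_yv-\kappa v_{tt}=v^q \tag{7.1}$$
that are $2\pi$-periodic in $t$.

*Function spaces.* Let $X_m$ be the space of functions $v=\sum_{k\ge0}v_k(y)\cos kt$, with $v_k$ continuous and radial, for which the norm $\sum_k\sup_y(1+|y|)^m|v_k(y)|$ is finite. The space $X_0$ is a Banach algebra. Hence
$$(v,q)\mapsto v^q=Q^q\exp\big(q\log(v/Q)\big)$$
is smooth from a neighbourhood of $(Q,q_0)$ in $X_{d-2}\times\mathbb R$ into $X_{d+1}$.

Let $T_\kappa$ act on the $k$-th mode as $(-\Delta+\kappa k^2)^{-1}$. For $k\ge1$, this operator has norm $O(k^{-2})$ on each weighted space, because its kernel decays exponentially. For $k=0$, Newton's formula gives
$$|y|^{d-2}(-\Delta)^{-1}f(y)=c_d\int f+O\big(\|f\|_{X_{d+1}}/|y|\big).$$
By the Arzelà–Ascoli theorem, $T_\kappa:X_{d+1}\to X_{d-2}$ is therefore compact. By the resolvent identity, it is smooth in $\kappa>0$.

*Bifurcation.* For small $\tau\in\mathbb R$ and small $\phi\in X_{d-2}$ with $\phi_0(0)=0$, define
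$$\mathcal F((\phi,\tau),\kappa)=Q+\phi-T_\kappa\big[(Q+\phi)^{q_0+\tau}\big]\in X_{d-2}.$$
Then $\mathcal F(0,\kappa)=0$. The linearization
$$L_\kappa(\phi,\tau)=\phi-T_\kappa\big(P\phi+\tau Q^{q_0}\log Q\big)$$
is Fredholm of index zero.

Suppose that $L_{\kappa_0}(\phi,\tau)=0$. Multiplying the zeroth mode by $PQ_1$ and integrating gives $\tau\int Q_1Q^{q_0}\log Q=0$. Integration by parts shows that
$$\int Q_1Q^{q_0}\log Q=\frac{d-2}{2(q_0+1)}\int Q^{q_0+1}>0 .$$
So $\tau=0$. Then $\phi_0$ is a radial solution of $-\Delta\phi_0=P\phi_0$ that vanishes at the origin, so $\phi_0=0$. For $k\ge1$, the mode $\phi_k$ lies in $L^2$ and solves $(-\Delta-P)\phi_k=-\kappa_0k^2\phi_k$. Hence the kernel is spanned by $\phi_*=(\psi\cos t,0)$.

The functional $f\mapsto\int P\psi f_1$ annihilates the range of $L_{\kappa_0}$. We have
$$\partial_\kappa L_{\kappa_0}\phi_*=\big((-\Delta+\kappa_0)^{-1}\psi\big)\cos t,$$
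and on this element the functional takes the value $\int\psi^2\ne0$. We obtain a continuous curve of solutions $(v_s,q_s,\kappa_s)$ of (7.1), with $v_s=Q+s\psi\cos t+o(s)$. These solutions are smooth and comparable to $Q$.

*Direction of the bifurcation.* By Caccioppoli's inequality, $v_s$ has finite energy per period. Multiply (7.1) by $v_s$ and by $y\cdot\nabla_yv_s$, using cutoffs in $y$, and integrate over one period. The two identities combine to give
$$\kappa_s\int(\partial_tv_s)^2=\Big(\frac d{q_s+1}-\frac{d-2}2\Big)\int v_s^{q_s+1}.$$
Hence $q_s<q_0$ for small $s\ne0$. By continuity, $q_s$ takes every value in some interval $(q_0-\varepsilon,q_0)$.

The function $u(y,t)=v_s(y,\sqrt{\kappa_s}\,t)$ solves $-\Delta u=u^{q_s}$ in $\mathbb R^n$. It is periodic in $t$ and comparable to $Q(y)$. So it is bounded and nonradial, and $\int_{B_R}u^{q_s+1}=O(R)$. ∎
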